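\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Painlev\'e Universality for Singular Contours]
{Correlation Functions and Tau-Functions for Contours with Cusps and Double Points.
Painlev\'e Universality in the Normal Matrix Model}
\author{Claude}
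\date{Autonomous unpublished manuscript}

\begin{abstract}
The $\tau$-function of a contour is the large $N$ limit of the partition function of
the normal matrix model whose eigenvalues fill the interior of the contour. We study
this model, for a general real-analytic potential, at the points where the contour is
singular. At every cusp and every double point we prove that the correlation functions
have a universal double scaling limit. It is the product of a Gaussian in the
transversal direction and a determinantal process along the axis of the singularity.
For double points this process is governed by the Painlev\'e~II hierarchy, and for
cusps of type $(2,4k+1)$ by the Painlev\'e~I hierarchy. The remaining cusps, including
the generic cusp of Laplacian growth, occur only at the boundary of the domain of
integration, and there the limit is the reproducing kernel of an explicit space of
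entire functions. For a Jordan contour with a cusp of type $(2,4k+1)$ we also prove
that the Toda $\tau$-function, after removal of an explicit Gaussian factor, converges
to the $\tau$-function of the pole-free solution of the Painlev\'e~I hierarchy.
\end{abstract}

\maketitle \tableofcontents

\section*{Introduction}

In 1945 Polubarinova-Kochina and Galin found that the interface in a Hele-Shaw cell can
form a cusp in finite time. Richardson later discovered that this flow, now called
Laplacian growth, preserves the harmonic moments $t_1,t_2,\dotsc$ of the contour and
changes only the enclosed area $\pi t_0$. M.~Mineev-Weinstein, P.B.~Wiegmann and
A.~Zabrodin~\cite{MWZ} recognized the moments as the times of the dispersionless
two-dimensional Toda hierarchy. L.A.~Takhtajan~\cite{Ta} realized the corresponding
$\tau$-function as a partition function of free bosons. From the Ward identities he
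derived the formulas that express the conformal map and the Bergman kernel of the
exterior domain through the second derivatives of $\log\tau$. The simplest of them is
\begin{equation}\label{ward}
\frac{\partial^2\log\tau}{\partial t_0^2}=2\log\rho,
\end{equation}
where $\rho$ is the transfinite diameter of the contour.

This theory is Gaussian and it is confined to smooth contours; non-smooth ones are left
as a problem in~\cite{Ta}. The flow $\partial/\partial t_0$ itself leaves the space of
smooth contours, either through a cusp or through a double point, where two arcs touch.
So one would like to know what replaces the free boson at such a contour.

The question has a precise meaning before the dispersionless limit is taken. The
$\tau$-function of the Toda hierarchy with dispersion $1/N$ is the partition function of
the normal matrix model~\cite{KKMWZ},
\begin{equation}\label{tau}
\tau_n=\frac{1}{n!}\int_{\Sigma^n}\prod_{i<j}|z_i-z_j|^2\prod_{j=1}^n e^{-NQ(z_j)}d^2z_j ,
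\end{equation}
where $\Sigma\subset\CC$ and $Q=|z|^2-2\re\sum t_jz^j$. As $n,N\to\infty$ with
$n/N\to t_0$, the eigenvalues $z_j$ fill a compact set $S$, the \emph{droplet}, which is
bounded by the contour with these moments~\cite{EF,HM}. We allow a general real-analytic
potential $Q$. By a theorem of M.~Sakai~\cite{Sa}, cusps and double points are then the
only possible singularities of $\partial S$.

Local correlations are known to be universal in the interior of the droplet (Y.~Ameur,
H.~Hedenmalm and N.~Makarov~\cite{AHM}) and at regular boundary points (H.~Hedenmalm and
A.~Wennman~\cite{HW}, J.~Cronvall and A.~Wennman~\cite{CW}). For singular points,
physicists predicted that the Toda hierarchy reduces to the integrable hierarchies and
Painlev\'e string equations of critical Hermitian matrix models~\cite{TBAZW,TWZ,LBW}.
For the Hermitian models themselves see~\cite{BI,CK,CV}. Y.~Ameur, N.-G.~Kang,
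N.~Makarov and A.~Wennman~\cite{AKMW} studied singular points of general droplets on the
usual scale $N^{-1/2}$, where non-trivial limits appear only at some distance from the
singularity. Painlev\'e~II asymptotics have been proved for special potentials, whose
planar orthogonal polynomials are also orthogonal on a contour~\cite{BBLM,BEG,BSY}. The
closest result to ours is due to T.~Kr\"uger, S.-Y.~Lee and M.~Yang~\cite{KLY}. For the
Gaussian potential with a point charge they found an anisotropic scaling and the
Painlev\'e~II kernel at a double point. As far as we know, no Painlev\'e limit has been
proved for a general potential, and the limiting kernel at the tip of a cusp has not been
found for any potential.

In Part 1 we determine the limit at all singular points. Suppose that at distance $x$
from the singular point the droplet has width $2bx^\nu$, and let $\kappa$ be the value of
$\partial\bar\partial Q$ at this point. Measure length along the axis in units of
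$(\kappa bN)^{-1/(\nu+1)}$ and across the axis in units of $(2\kappa N)^{-1/2}$.
Theorem~\ref{main} states that in the resulting coordinates $X,Y$ the correlation kernel
converges to
\begin{equation*}
\bK_s(X,X')\,\frac{1}{\sqrt\pi}\,e^{-(Y^2+Y'^2)/2},
\end{equation*}
where $s$ is the rescaled difference $n-N$, that is, the time of Laplacian growth. For a
double point $\nu=2k$, and $\bK_s$ is the kernel of the $k$-th equation of the
Painlev\'e~II hierarchy. For a cusp in the interior of $\Sigma$ one has $\nu=2k+\frac12$,
and $\bK_s$ is the kernel of the $2k$-th equation of the Painlev\'e~I hierarchy. The
theorem also covers cusps of every order on the boundary of $\Sigma$, which is the only
place where the generic cusp $\nu=\frac32$ can occur. The droplet may have any topology
and any number of other singular points.

In Part 2 we turn to the $\tau$-function. For a Jordan contour with one cusp of order
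$\nu=2k+\frac12$ and for $m=O(N^{1/(4k+3)})$, Theorem~\ref{tauthm} gives
\begin{equation*}
\log\frac{\tau_{N+m}}{\tau_N}=mL_N+m^2\log\rho+\log\tau_{\mathrm{PI}}(s)+o(1).
\end{equation*}
Here $L_N$ is explicit, the quadratic term is the one prescribed by the Ward
identity~\eqref{ward}, and $\tau_{\mathrm{PI}}$ is the $\tau$-function of the pole-free
solution of the $2k$-th equation of the Painlev\'e~I hierarchy.

The reason for these results is geometric. On the critical scale the droplet is much
thinner than $N^{-1/2}$, so the norm of a polynomial becomes an integral over a line. The
exterior of the droplet survives as a growth condition in the complex plane. Following
the general scheme of D.~Lubinsky~\cite{Lu} and of~\cite{CW}, we prove convergence of
Hilbert spaces of polynomials to a Hilbert space of entire functions, by means of a
compactness argument and H\"ormander's estimate. The new ingredients are a normal form of
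the potential at a singular point, a scale-invariant Hardy space estimate, and a
multiplier that makes the $\bar\partial$-correction exponentially small. In Part 2 we use
the $\bar\partial$-problem of A.~Its and L.A.~Takhtajan~\cite{IT} with the error function
ansatz of H.~Hedenmalm~\cite{He}, and glue it to a Painlev\'e parametrix of the kind used
in~\cite{CV}.

The paper is organized as follows. Section 1 contains the facts on droplets in 1.1, the
normal form in 1.2, the limiting spaces in 1.3, and their relation to the Painlev\'e
hierarchies in 1.4. In Section 2 we prove that the spaces of polynomials converge, and in
Section 3 we deduce universality and the law of the extreme eigenvalue at a cusp. Section
4 prepares the data for Part 2. In Section 5 we construct an approximate orthogonal
polynomial and its dual, and in Section 6 we compute the $\tau$-function.

Throughout, $C$ and $c$ denote positive constants that do not depend on $N$, and $N$ is
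assumed to be large.

\part{Correlation Functions at Singular Points}

\section{Mathematical set-up}

\subsection{Droplets}
Let $\Sigma\subset\CC$ be a closed set with non-empty interior, for example $\Sigma=\CC$.
\begin{itemize}
\item[\textbf{Q1.}] The function $Q:\Sigma\to\RR$ is continuous. If $\Sigma$ is unbounded,
then $\liminf_{z\to\infty}Q(z)/\log|z|^2>1$.
\end{itemize}
Let $\mu$ be the probability measure on $\Sigma$ that minimizes
$-\iint\log|z-w|\,d\mu\,d\mu+\int Q\,d\mu$. Its support $S$ is the droplet. There is a
constant $c_Q$ such that
\begin{equation*}
\check Q(z):=\int\log|z-w|^2d\mu(w)+c_Q
\end{equation*}
satisfies $\check Q\le Q$ on $\Sigma$ and $\check Q=Q$ on $S$, up to polar sets. We assume
the following.
\begin{itemize}
\item[\textbf{Q2.}] $Q$ extends to a real-analytic function with $\partial\bar\partial Q>0$
in a neighborhood of $S$ in $\CC$, and $Q>\check Q$ on $\Sigma\setminus S$.
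\item[\textbf{Q3.}] The set $S\cap\partial\Sigma$ is finite. Each of its points is a cusp
of $S$, near which $\Sigma$ is bounded by a $C^1$ arc transversal to the axis of the cusp.
\end{itemize}
Condition \textbf{Q3} is empty if $\Sigma=\CC$. Under these assumptions
$d\mu=\pi^{-1}\partial\bar\partial Q\,d^2z$ on $S$ (see~\cite{HM}). Hence $\check Q\in
C^1(\CC)$, and the function
\begin{equation*}
u:=Q-\check Q
\end{equation*}
vanishes on $S$ together with its gradient.

Let $Q(z,w)$ be the holomorphic function with $Q(z,\bar z)=Q(z)$. Near a point of
$\partial S$ the equation $\partial_1Q(z,\mathsf S(z))=\partial\check Q(z)$ defines a
\emph{Schwarz function} $\mathsf S$: it is continuous, holomorphic off $S$, and equal to
$\bar z$ on $S$. Sakai's theorem~\cite{Sa} describes the boundaries that have a Schwarz
function. Its degenerate cases, in which $S$ is locally contained in an arc, are excluded
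since $\mu$ is absolutely continuous. Thus every $z_0\in\partial S$ is of one of three
types.
\begin{itemize}
\item[(a)] A \emph{regular point}: near $z_0$ the complement of $S$ is one side of a
regular analytic arc.
\item[(b)] A \emph{double point}: near $z_0$ the complement has two components, bounded by
two distinct regular analytic arcs that are tangent at $z_0$.
\item[(c)] A \emph{cusp}: near $z_0$ the complement is the image of a half-disk
$\{|\omega|<r_0,\ \im\omega>0\}$ under a map $T$ that is holomorphic in the whole disk and
injective on the closed half-disk, and $T-z_0$ has a double zero at $0$.
\end{itemize}
We call the local components of the complement \emph{sides}. In case (b) each side is also
the image of a half-disk under such a map $T$, but with $T'(0)\ne0$.

Denote by $\cG$ the Green's function of the unbounded component of $\CC\setminus S$, with
$\cG=\log|z|+O(1)$ at $\infty$, extended by zero. It is continuous and subharmonic on $\CC$.

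\subsection{Normal form}
Fix a singular point, move it to $0$, and put $\kappa=\partial\bar\partial Q(0)$. Set
\begin{equation*}
p=1,\ J=\RR\ \text{ for a double point},\qquad p=2,\ J=[0,\infty)\ \text{ for a cusp}.
\end{equation*}
After a rotation, $S$ is locally the region between two graphs $\Gamma_+$ (upper) and
$\Gamma_-$ (lower) over $J$, tangent to the real axis. The vertical distance between them is
\begin{equation*}
2b\,(\re z)^\nu(1+o(1)),\qquad b>0.
\end{equation*}
For a double point $\nu\in\{2,4,\dotsc\}$. For a cusp the two graphs are given by the
values of one analytic function at $\pm\sqrt{\re z}$, so that
$\nu\in\{\frac32,\frac52,\dotsc\}$. In both cases $p(\nu+1)$ is an odd integer.

By the \emph{root} of $\xi\in\CC$ we mean that one of the two numbers $\pm\xi^{1/p}$ which
lies in the closed upper half-plane. The square of the root is holomorphic in $\xi$.

\begin{lemma}\label{normal}
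Near $0$ there are a holomorphic coordinate $\xi=x+iy=z+O(z^2)$ and a holomorphic function
$h$ with the following properties as $\xi\to0$. Let $t$ be the root of $\xi$, and put
\begin{equation*}
\vartheta=\frac{2\kappa b}{\nu+1}\,t^{p(\nu+1)},\qquad W=Q-2\re h,\qquad
\tilde u=W-2\im\vartheta .
\end{equation*}
\begin{itemize}
\item[(i)] $\Gamma_\pm$ are the graphs of functions $y_\pm(x)=\pm bx^\nu(1+o(1))$, $x\in J$,
and $u=\tilde u$ off $S$.
\item[(ii)] For $x\in J$ and $\pm y\ge0$ we have
$\tilde u=(2\kappa+o(1))(y-y_\pm(x))^2$. The analytic continuations $u_\pm$ of $\tilde u$
across $J$ satisfy this formula for $y$ of either sign.
\item[(iii)] $W=(2\kappa+o(1))y^2+O(|x|^\nu|y|+|x|^{2\nu})$.
\item[(iv)] For a cusp, $\tilde u\ge c(y^2+|x|^{\nu+1})$ on $\Sigma\cap\{x\le0\}$. If the cusp
is an interior point of $\Sigma$, then $\nu=2k+\frac12$ with $k\ge1$.
\item[(v)] $\cG=\gamma\im t+\beta y+O(|t|^2)$ with constants $\gamma\ge0$ and $\beta\in\RR$,
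where $\beta=0$ for a cusp.
\end{itemize}
\end{lemma}

\begin{proof}
On a side we have $\check Q=2\re g$ with $g'=\partial_1Q(z,\mathsf S(z))$. Normalize $T$ so
that $T(\omega)=\pm\omega+\dotsb$ if $p=1$ and $T(\omega)=\omega^2+\dotsb$ if $p=2$. Since
$\mathsf S(T(\omega))=\overline{T(\bar\omega)}$, both $\mathsf S$ and $g$ extend to
holomorphic functions of $z^{1/p}$ near $0$, and $\mathsf S'(z)\to1$. Let
$g_\pm,\mathsf S_\pm$ be the branches that belong to $\Gamma_\pm$, with $g_+(0)=g_-(0)$. For
$p=2$ we consider them in the plane slit along the negative axis. The function
$h=(g_++g_-)/2$ is holomorphic at $0$.

Let $z_\pm\in\Gamma_\pm$ have the same real part, so that $z_+-z_-$ is pure imaginary. Then
\begin{equation*}
\mathsf S_+(z_+)-\mathsf S_-(z_+)=\bar z_+-\bar z_--(z_+-z_-)(1+o(1))=-4ib\,z_+^\nu(1+o(1)).
\end{equation*}
Also $g_+'-g_-'=(\kappa+o(1))(\mathsf S_+-\mathsf S_-)$. Hence $i(g_+-g_-)/2$ equals
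$\frac{2\kappa b}{\nu+1}z^{\nu+1}$ times a function that tends to $1$. This function is
holomorphic in $z$, because for $p=2$ the difference $g_+-g_-$ is odd in $\sqrt z$. So we
can define $\xi$ by
\begin{equation*}
g_\pm=h\mp i\,\frac{2\kappa b}{\nu+1}\,\xi^{\nu+1}.
\end{equation*}

The functions $u_\pm=Q-2\re g_\pm$ are $C^2$ up to $0$ and vanish on $\Gamma_\pm$ with their
gradients. At $0$ we have $\partial\bar\partial u_\pm=\kappa$ and
$\partial^2u_\pm=-\kappa\mathsf S_\pm'=-\kappa$. Therefore
$\partial_y^2u_\pm=4\kappa+o(1)$, and Taylor's formula gives
$u_\pm=(2\kappa+o(1))(y-y_\pm)^2$. The difference $u_--u_+$ is thus positive on $\Gamma_+$
and negative on $\Gamma_-$. It is a positive multiple of $\im\xi^{\nu+1}$, so $y_-<0<y_+$
for $x\neq0$. It vanishes for $y=0$, so $y_+/y_-\to-1$. This proves (i) and (ii).

Since $W=(u_++u_-)/2$, we have $W(x,0)=O(|x|^{2\nu})$ and $\partial_yW(x,0)=O(|x|^\nu)$ for
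$x\in J$. As $W$ is real-analytic, these bounds hold for $x$ of either sign, and (iii)
follows. For a cusp and $x\le0$ we have
$\im t^{2\nu+2}=-|x|^{\nu+1}\sin\pi\nu+O(|\xi|^\nu|y|)$, so that
\begin{equation}\label{front}
W=2\kappa y^2+o(y^2+|x|^{\nu+1}),\quad
\im\vartheta=-\frac{2\kappa b\sin\pi\nu}{\nu+1}|x|^{\nu+1}+o(y^2+|x|^{\nu+1}).
\end{equation}
If $0$ is interior to $\Sigma$, then $u\ge0$ forces $\sin\pi\nu=1$. If $0\in\partial\Sigma$,
then $|x|\le C|y|$ on $\Sigma\cap\{x\le0\}$. In both cases (iv) follows from~\eqref{front}.

Finally, on each side $\cG\circ T$ is harmonic, non-negative, and zero on the diameter. By
reflection it equals $\gamma'\im\omega+O(|\omega|^2)$ with $\gamma'\geq0$, and
$t=\omega+O(\omega^2)$. For a cusp put $\gamma=\gamma'$. For a double point let
$\gamma\pm\beta$ be the values of $\gamma'$ on the upper and lower sides. On $S$ formula (v)
holds because $\im t$ and $y$ are $O(|t|^2)$ there by (i).
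\end{proof}

We put $y_\pm(x)=0$ for $x\notin J$. Note that $\gamma>0$ exactly when $0$ lies on the
boundary of the unbounded component of $\CC\setminus S$.

\begin{remark}\label{examples}
All these singularities occur already for the potentials $Q=|z|^2-2\re\sum t_jz^j$. For
instance, let $\Gamma$ be a Jordan curve around the origin, enclosing area $\pi$, whose
exterior Riemann map extends holomorphically across the unit circle. Its Schwarz function
continues the interior Cauchy integral $\sum jt_jz^{j-1}$ of $\bar z$ to a neighborhood of
$\Gamma$. By~\eqref{front}, conditions \textbf{Q1--Q3} hold if $\Sigma$ is a thin
neighborhood of the closed interior of $\Gamma$, cut off transversally at the cusps with
$\sin\pi\nu=-1$.
\end{remark}

\subsection{Spaces of entire functions}
Put $I=\RR$ if the singular point is interior to $\Sigma$, and $I=[0,\infty)$ otherwise. For
$s\in\RR$ define
\begin{equation*}
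\theta_s(w)=\frac{2}{\nu+1}\,w^{p(\nu+1)}+sw,\qquad \Theta_s(\zeta)=\im\theta_s(w),
\end{equation*}
where $w$ is the root of $\zeta$. Let $\cH_s$ be the space of entire functions $f$ such that
\begin{equation}\label{rays}
\sup_{\varphi}\int_0^\infty|f(re^{i\varphi})|^2e^{-2\Theta_s(re^{i\varphi})}dr<\infty,
\qquad\text{with the norm}\quad\|f\|_I^2=\int_I|f(X)|^2dX .
\end{equation}
It depends only on $\nu$, $I$ and $s$, and it increases with $s$.

Let $H^2_\pm$ be the Hardy spaces of the upper and lower half-planes. We use the theorem of
Dzhrbashyan and Avetisyan (see~\cite{Se}): a holomorphic function in a half-plane belongs to
$H^2$ if and only if its $L^2$-norms on the rays from $0$ are bounded, and their supremum is
an equivalent norm. Applied in the variable $w$, it shows that the supremum in~\eqref{rays}
is comparable to $\int_J|f|^2dX$. The latter is comparable to $\|f\|_I^2$, since $\Theta_s$
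is bounded above on $I$. The pointwise bound in $H^2$ gives
$|f(\zeta)|\le C\|f\|_I\dist(\zeta,J)^{-1/2}$ on every annulus centered at $0$. The right
side is integrable, so point evaluations are locally uniformly bounded. Thus $\cH_s$ is a
Hilbert space with a reproducing kernel, which we denote by $\bK_s(\zeta,\zeta')$.

\begin{lemma}\label{dense}
The space $\cH_s$ is infinite-dimensional, and $\bigcup_{\sigma<s}\cH_\sigma$ is dense in it.
\end{lemma}

\begin{proof}
Let $\mathcal N_s$ be the space of entire functions $F$ with
$(w\pm i)^{(p-1)/2}e^{\pm i\theta_s}F\in H^2_\pm$. It is invariant under $w\mapsto-w$. For
$p=1$ it is $\cH_s$. For $p=2$ the map $f\mapsto f(w^2)$ identifies $\cH_s$ with its even
part, and division by $w$ embeds the odd part into the even one. So it suffices to prove
both statements for $\mathcal N_s$ with the norm of $L^2(\RR,|w+i|^{p-1}dw)$.

Let $\mathsf T[a]$ be the Toeplitz operator on $H^2_+$ with symbol $a$, and consider the
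unimodular symbol
\begin{equation*}
a_s=e^{2i\theta_s(w)}\Big(\frac{w+i}{w-i}\Big)^{(p-1)/2}.
\end{equation*}
By Morera's theorem, $F\mapsto(w+i)^{(p-1)/2}e^{i\theta_s}F$ maps $\mathcal N_s$ isometrically
onto $\ker\mathsf T[\bar a_s]$. We have
$\mathsf T[\bar a_s]\mathsf T[a_s]=1-\mathsf A_s^*\mathsf A_s$, where $\mathsf A_s$ is the
Hankel operator with symbol $a_s$. The function $a_0$ is bounded and holomorphic for
$0\le\im w\le\frac12$, and it is integrable on the line $\im w=\frac12$. Hence the Fourier
transform turns $\mathsf A_s$ into the operator on $L^2(0,\infty)$ with kernel
$\hat a(x+x'+2s)$, where
\begin{equation*}
\hat a(x)=\frac1{2\pi}\int_{\RR+i/2}a_0(w)e^{ixw}dw=O(e^{-x/2}).
\end{equation*}
So $\mathsf A_s$ is Hilbert--Schmidt and depends continuously on $s$. In particular, the
range of $\mathsf T[\bar a_s]$ has finite codimension for every $s$.

Now $\mathsf T[\bar a_s]=\mathsf T[e^{-2iw}]\mathsf T[\bar a_{s-1}]$, and the first factor has
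infinite-dimensional kernel. Therefore $\ker\mathsf T[\bar a_s]$ is infinite-dimensional. By
Coburn's lemma (see~\cite{Ni}) a non-zero Toeplitz operator and its adjoint cannot both have
a kernel. Hence $\mathsf T[a_s]$ is injective and $1-\mathsf A_s^*\mathsf A_s$ is invertible.
The orthogonal projection onto $\ker\mathsf T[\bar a_s]$ is
$1-\mathsf T[a_s](1-\mathsf A_s^*\mathsf A_s)^{-1}\mathsf T[\bar a_s]$. It is strongly
continuous in $s$, and so is multiplication by $e^{-i\theta_s}$. This proves the density.
\end{proof}

\subsection{Painlev\'e kernels}
Let $I=\RR$. We recall two Riemann--Hilbert problems. All contours are oriented from left to
right, the jump matrix is $\Psi_-^{-1}\Psi_+$, and $\sigma_3=\mat{1}{0}{0}{-1}$.

\emph{The case $\nu=2k$.} Take one curve in each half-plane, with ends asymptotic to the rays
that make the angle $\pi/(4k+2)$ with the real axis. For every real $s$ there is a matrix
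function $\Psi$ with the jump $\mat{1}{0}{1}{1}$ on the upper curve, the jump
$\mat{1}{-1}{0}{1}$ on the lower curve, and
$\Psi=(1+O(\zeta^{-1}))e^{-i\theta_s(\zeta)\sigma_3}$ at $\infty$. Up to a rescaling of $\zeta$
and $s$, this is the problem for the Hastings--McLeod solution of the $k$-th equation of the
Painlev\'e~II hierarchy~\cite[Section 2]{CCG}. Denote by $-\psi^-$ and $\psi^+$ the first and
second columns of $\Psi$ between the curves, continued to entire functions. Put
$\phi=\psi^+-\psi^-$ and $\Delta=1$.

\emph{The case $\nu=2k+\frac12$.} Put $\delta_0=\pi/(4k+3)$. By~\cite[Theorem 1.1 and Sections
2.1--2.2]{Cl}, for every real $s'$ there is a unique matrix function $\Psi(\zeta')$, bounded at
$0$, with the jumps $\mat{1}{1}{0}{1}$, $\mat{0}{1}{-1}{0}$, $\mat{1}{0}{1}{1}$ on the rays
$\arg\zeta'=0$, $\pi$, $\pm(\pi-\delta_0)$ respectively, and such that, with some constant $H$,
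\begin{equation*}
\Psi=\frac{\zeta'^{-\sigma_3/4}}{\sqrt2}\mat{1}{1}{-1}{1}e^{-\frac{\pi i}{4}\sigma_3}
\Big(1-\frac{H\sigma_3}{\zeta'^{1/2}}+O\big(\zeta'^{-1}\big)\Big)
e^{-\left(\frac{2}{\nu+1}\zeta'^{\nu+1}+s'\zeta'^{1/2}\right)\sigma_3}.
\end{equation*}
The solution is analytic in $s'$ near the real axis, and the expansion is locally uniform
there. It continues to all orders in $\zeta'^{-1/2}$, since after removal of the exponential
the triangular jumps tend to the identity faster than any power. Moreover
$\partial_{s'}^2\Psi_{11}=(\zeta'+2q(s'))\Psi_{11}$, where $q$ is a real solution of the $2k$-th
equation of the Painlev\'e~I hierarchy without real poles. For $k=1$ the equation is
\begin{equation*}
q''''=4s'-40q^3+10q'^2+20qq''.
\end{equation*}

We put $\zeta'=-\zeta$, $s'=-s$, and regard $H$ as a function of $s$. Substitution of the
expansion into the equation for $\Psi_{11}$ gives
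\begin{equation}\label{Hq}
dH/ds=-q(-s).
\end{equation}
Multiply the two rows of $\Psi$ by $\sqrt2$ and $-i\sqrt2$. Let $\phi$ and $-\psi^\pm$ be its
columns in the sector of the half-plane $\pm\im\zeta>0$ adjacent to the negative
$\zeta$-axis, continued to entire functions. Then $\phi=\psi^+-\psi^-$, and we put
$\Delta=2i$. In view of the jump relations, the expansion of $\Psi$ says that the components
with indices $j=0,1$ satisfy
\begin{equation}\label{asym}
\begin{aligned}
\phi_j&\sim w^{-1/2}e^{-i\theta_s(w)}A_j(w), &&\delta_0\le\arg\zeta\le2\pi-\delta_0,\\
\psi^+_j&\sim-iw^{-1/2}e^{i\theta_s(w)}A_j(-w), &&-\delta_0\le\arg\zeta\le\pi,\\
\psi^-_j&\sim-iw^{-1/2}e^{i\theta_s(w)}A_j(-w), &&\pi\le\arg\zeta\le2\pi+\delta_0 .
\end{aligned}
\end{equation}
Here $w=\zeta^{1/2}$ with $\arg w=\frac12\arg\zeta$, and $A_j(w)=w^j(1-iH/w+\dotsb)$ are formal
series in $1/w$. The matrix $-i\overline{\Psi(\bar\zeta')}\sigma_3$ solves the same problem as
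$\Psi$. So for real $s$ the number $H$ is real, and $\bar\phi_0=i\phi_0$ on $\RR$.

\begin{proposition}\label{painleve}
If $I=\RR$, then for real $X,X'$
\begin{equation*}
\bK_s(X,X')=\frac{\det(\phi(X'),\phi(X))}{2\pi i\Delta\,(X-X')}.
\end{equation*}
\end{proposition}

Up to a linear change of variables these are the standard kernels of the Painlev\'e~II and
Painlev\'e~I hierarchies (cf.~\cite{BI,CK,CV,CIK}).

\begin{proof}
In both cases $\det(\phi,\psi^\pm)=\Delta$. Also $|\phi|\le C(1+|\zeta|)^{1/4}e^{\Theta_s}$
everywhere, and $|\psi^\pm|\le C(1+|\zeta|)^{1/4}e^{-\Theta_s}$ for $\pm\im\zeta\ge0$. For
$\im\zeta'>0$ put
\begin{equation*}
L^\pm(\zeta)=\frac{\det(\phi(\zeta'),\psi^\pm(\zeta))}{2\pi i\Delta\,(\zeta-\zeta')},\qquad
L=L^+-L^-.
\end{equation*}
The function $L$ is entire and is $O((1+|\zeta|)^{-3/4}e^{\Theta_s})$, so $L\in\cH_s$. Let
$f\in\cH_s$. Then $fe^{i\theta_s(w)}$ belongs to $H^2_\pm$ as a function of $\zeta$. So does
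$L^\pm e^{-i\theta_s(w)}$, except that $L^+$ has a pole at $\zeta'$ with residue $1/2\pi i$.
Hence $\int_\RR fL^+=f(\zeta')$ and $\int_\RR fL^-=0$, so that $\int_\RR fL=f(\zeta')$. By
continuity this holds for real $\zeta'$. Since $f\mapsto\overline{f(\bar\zeta)}$ is an
isometry of $\cH_s$, the kernel $\bK_s$ is real on $\RR\times\RR$, and so
$L=\bK_s(\cdot,\zeta')$.
\end{proof}

\section{Scaling limit of the spaces of polynomials}

Let $\cP_n$ be the space of polynomials of degree less than $n$. For functions on $\Sigma$ put
$\|P\|^2=\int_\Sigma|P|^2e^{-NQ}d^2z$. Introduce the scales
\begin{equation*}
\epsilon=(\kappa bN)^{-1/(\nu+1)},\qquad\ell=\epsilon^{-1/p},\qquad
\delta=\frac1{\epsilon\sqrt{2\kappa N}}.
\end{equation*}
Since $\nu>1$, the number $\delta$ decays as a power of $N$, and
$\sqrt N\epsilon^\nu=O(\delta)$. The \emph{double scaling limit} is
\begin{equation}\label{ds}
n=N+m,\qquad m=O(\ell),\qquad\gamma m/\ell\to s .
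\end{equation}
We use the coordinates
\begin{equation*}
\zeta=\xi/\epsilon=X+i\delta Y,\qquad\text{that is,}\quad x=\epsilon X,\quad y=Y/\sqrt{2\kappa N}.
\end{equation*}
The root of $\zeta$ is $w=\ell t$, and $N\vartheta=\theta_0(w)$. By parts (ii) and (iv) of
Lemma~\ref{normal}, on $\Sigma$ near $0$ we have
\begin{equation}\label{linear}
\ell\dist(z,\partial S)^{1/p}\le1+\dist(z,\partial S)/\epsilon\le C\big(1+\sqrt{N\tilde u}\big).
\end{equation}

Put $\lambda=\epsilon\sqrt{\pi/(2\kappa N)}$ and associate with a polynomial $P$ the function
\begin{equation*}
f_P(\zeta)=\lambda^{1/2}P(z)\,e^{-Nh(z)+i\beta m\xi},
\end{equation*}
which is holomorphic for $|\zeta|<c/\epsilon$. Then
\begin{equation}\label{weight}
|P|^2e^{-NQ}d^2z=|f_P(X+i\delta Y)|^2\,\varpi_N\,dX\,dY,\qquad
\varpi_N=\frac{e^{-NW+2\beta my}}{\sqrt\pi}\Big|\frac{dz}{d\xi}\Big|^2 .
\end{equation}
By Lemma~\ref{normal}(iii), $\varpi_N\to\pi^{-1/2}e^{-Y^2}$ locally uniformly in $(X,Y)$. The
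characteristic function of $\Sigma$ tends almost everywhere to that of $I\times\RR$.

\subsection{Global estimates}
The growth of polynomials is governed by the function
\begin{equation*}
U_N=N\check Q+2m\cG .
\end{equation*}
It is harmonic off $S$, equals $NQ$ on $S$, and equals $2n\log|z|+O_N(1)$ at $\infty$. Let
$\Pi$ be the monic polynomial with simple zeros at the points of $S\cap\partial\Sigma$.

\begin{lemma}\label{global}
\begin{itemize}
\item[(i)] If $\deg P\le n$, then
$|\Pi P|^2\le CN\|P\|^2e^{U_N+2\cG\deg\Pi}$ on $\CC$.
\item[(ii)] Suppose that $\tilde U_N$ is subharmonic on $\CC$ and that
\begin{equation}\label{minor}
|\tilde U_N-U_N|\le e_N\ \text{ on }\CC,\qquad\tilde U_N\le NQ+e_N\ \text{ on }\Sigma .
\end{equation}
Then for every bounded function $F$ with support in a fixed disk, the equation
$\bar\partial v=F$ has a solution such that $v=O(z^{n-1})$ at $\infty$ and
\begin{equation*}
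\|v\|^2\le Ce^{2e_N}\int_\CC|F|^2e^{-U_N}d^2z .
\end{equation*}
\item[(iii)] For every $\eta>0$ and all large $N$ there is such a function $\tilde U_N$ with
$e_N=2\eta|m|$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $z\in S$ and $r\le N^{-1/2}$. Absorb the linear Taylor polynomial of $Q$ at $z$ into a
holomorphic factor and apply the mean value inequality. This gives
\begin{equation}\label{submean}
|P(z)|^2e^{-NQ(z)}\le Cr^{-2}\int_{|z'-z|<r}|P|^2e^{-NQ}d^2z' .
\end{equation}
By \textbf{Q3} the disk lies in $\Sigma$ if $r=c\min(N^{-1/2},|\Pi(z)|)$. This proves (i) on
$S$, and the maximum principle extends it to $\CC\setminus S$.

(ii) By H\"ormander's theorem~\cite[Theorem 4.2.6]{Ho} there is a solution with
\begin{equation*}
\int_\CC|v|^2e^{-\tilde U_N}(1+|z|^2)^{-1}d^2z\le\int_\CC|F|^2e^{-\tilde U_N}(1+|z|^2)\,d^2z .
\end{equation*}
It is holomorphic near $\infty$, and finiteness of the left side gives $v=O(z^{n-1})$. By
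\eqref{minor} and \textbf{Q1} we have $\tilde U_N+\log(1+|z|^2)\le NQ+e_N+C$ on $\Sigma$. The
estimate follows.

(iii) For $m\ge0$ take $\tilde U_N=N\check Q+2m\max(\cG-\eta,0)$. By \textbf{Q1} and
\textbf{Q2} we have $u\ge c_\eta\cG$ on $\Sigma\cap\{\cG\ge\eta\}$. Hence $\tilde U_N\le NQ$
for large $N$.

For $m<0$ exhaust the interior of $S$ by compact sets with smooth boundaries. Their Green's
functions $\cG_j$ decrease to a subharmonic function that vanishes in the interior of $S$.
Every point of $S$ lies in the closure of a component of the interior, and a domain is
non-thin at each point of its closure~\cite[Theorem 3.8.3]{Ra}. So the limit vanishes on $S$.
By Dini's theorem and the maximum principle, $\cG_j\to\cG$ uniformly on $\CC$. Mollifying
$\cG_j$, we get a smooth function $\tilde\cG\ge0$ with $|\tilde\cG-\cG|\le\eta$ whose Laplacian
is supported in $S$. Since $\partial\bar\partial Q\ge c$ on $S$ and $m=o(N)$, the function
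$\tilde U_N=N\check Q+2m\tilde\cG$ is subharmonic for large $N$, and it
satisfies~\eqref{minor}.
\end{proof}

\subsection{Compactness}
\begin{proposition}\label{compact}
In the limit~\eqref{ds}, let $P_N\in\cP_n$ and $\|P_N\|\le C$. Then the functions $f_{P_N}$ are
locally uniformly bounded. If they converge to $f$ along a subsequence, then $f\in\cH_s$ and
$\|f\|_I\le\liminf\|P_N\|$ along this subsequence.
\end{proposition}

\begin{proof}
Consider a side, parameterized by $z=T(\omega)$ on a small fixed half-disk $|\omega|\le r_0$,
$\im\omega\ge0$, with $t=\omega+O(\omega^2)$. There $U_N=2\re g_N$ with $g_N$ holomorphic in
$\omega$, and by the proof of Lemma~\ref{normal}
\begin{equation*}
g_N=Nh-i\beta m\xi-iN\vartheta-i\gamma mt+O(m|t|^2).
\end{equation*}
Thus $\lambda^{1/2}P_Ne^{-g_N}=f_{P_N}e^{i\theta_s(w)+o(1)}$ for bounded $w$. For a large fixed
integer $M$ put
\begin{equation*}
\Phi_N(\omega)=\lambda^{1/2}P_Ne^{-g_N}\sqrt{T'(\omega)}\,
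\Big(\frac{\ell\omega}{\ell\omega+i}\Big)^M\big(1-i\sqrt\ell\,\omega\big)^{-M}.
\end{equation*}
The last two factors have modulus at most $1$. By Lemma~\ref{global}(i) we have
$|P_Ne^{-g_N}|\le C\sqrt N|\omega|^{-p}$. On the semicircle the last factor is
$O(\ell^{-M/2})$. Where $|z|\le N^{-1/2}$ we have $|\ell\omega|\le C\delta^{1/p}$. So if $M$ is
large, then $\Phi_N=O(N^{-1})$ on both of these sets.

On the rest of the diameter apply~\eqref{submean} with $r=cN^{-1/2}$ and integrate along
$\partial S$. A disk of radius $r$ meets $\partial S$ in length $O(r)$. Therefore
\begin{equation*}
\int_{-r_0}^{r_0}|\Phi_N|^2d\omega\le C\lambda\sqrt N\|P_N\|^2+O(N^{-2})\le C\epsilon .
\end{equation*}
By Cauchy's formula, for $|\omega|\le r_0/2$ the function $\Phi_N$ is the Cauchy integral of its
values on the diameter, up to $O(N^{-1})$. In particular,
\begin{equation}\label{hardy}
|\Phi_N(\omega)|^2\le C\epsilon/\im\omega .
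\end{equation}
Moreover, on bounded sets the functions
$\hat\Phi_N(\hat\omega)=(\epsilon\ell)^{-1/2}\Phi_N(\hat\omega/\ell)$ differ by $o(1)$ from a
bounded sequence in $H^2_+$. Note that
$(\epsilon\ell)^{-1}T'(\hat\omega/\ell)\to\pm p\,\hat\omega^{p-1}$ and $w=\hat\omega+o(1)$.

Consider an annulus $1\le|\zeta|\le L$. In it the droplet lies within
$O(\epsilon^{\nu-1})=o(\delta)$ of $J$. So at the points with $\dist(\zeta,J)\ge\delta$,
inequality~\eqref{hardy} gives $|f_{P_N}|\le C\dist(\zeta,J)^{-1/2}$. The remaining points of
the annulus belong to $\Sigma$, and by~\eqref{weight} the integral of $|f_{P_N}|^2d^2\zeta$ over
them is $O(\delta)$. Hence the functions $f_{P_N}$ are bounded in $L^1$ of the annulus. By the
mean value inequality and the maximum principle they are locally uniformly bounded on $\CC$.

Let $f_{P_N}\to f$. The limit of $\hat\Phi_N$ belongs to $H^2_+$, and it is a non-zero constant
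times
\begin{equation*}
f(\zeta)\,e^{i\theta_s(w)}\,w^{(p-1)/2}\Big(\frac w{w+i}\Big)^M .
\end{equation*}
This holds for each side, and $f$ is entire, so $f$ satisfies~\eqref{rays}. The inequality for
the norms follows from~\eqref{weight} and Fatou's lemma.
\end{proof}

\subsection{Approximation}
\begin{proposition}\label{approx}
Let $f\in\cH_\sigma$ with $\sigma<s$. In the limit~\eqref{ds} there are $P_N\in\cP_n$ such that
$\|P_N\|\to\|f\|_I$ and $f_{P_N}\to f$ locally uniformly.
\end{proposition}

\begin{proof}
We choose a large constant $A$, and then $r$ so small that $4A|t|\le\min(1,s-\sigma)$ for
$|\xi|\le r$. Let $\chi$ be a smooth cut-off function, $0\le\chi\le1$, with support in
$|\xi|<r$ and equal to $1$ for $|\xi|\le r/2$. Put
\begin{equation*}
P^0=\lambda^{-1/2}e^{Nh-i\beta m\xi}\,e^{-A\ell t^2}f(\xi/\epsilon).
\end{equation*}
This function is holomorphic. The multiplier $e^{-A\ell t^2}=e^{-Aw^2/\ell}$ tends to $1$ for
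bounded $\zeta$.

Let $F=|f|e^{-\Theta_\sigma}$. In each half-plane $F$ is the modulus of a function from
$H^2_\pm$. By the Hardy--Littlewood maximal theorem, $F^*(X)=\sup_{\re\zeta=X}F(\zeta)$ belongs
to $L^2(\RR)$. Since $-\re t^2=2(\im t)^2-|t|^2$, we have
\begin{equation}\label{test}
\lambda|P^0|^2e^{-NQ}=F^2\exp\big\{-N\tilde u+2\sigma\ell\im t+2\beta my
+4A\ell(\im t)^2-2A\ell|t|^2\big\}.
\end{equation}

First we compute the norm. The three middle terms in the exponent are at most $C\ell\im t$, with
$C$ independent of $A$. The function $\im t$ is H\"older continuous of order $1/p$ in $\xi$, and
it is $O(|t|^2)$ on $\partial S$. So~\eqref{linear} gives
$\ell\im t\le C(1+\sqrt{N\tilde u}+\ell|t|^2)$ on $\Sigma$. If $A$ is large, it follows that on
$\Sigma\cap\{\pm y\geq0\}$
\begin{equation*}
\lambda|\chi P^0|^2e^{-NQ}\le CF^*(X)^2e^{-N\tilde u/2}\le CF^*(X)^2e^{-cN(y-y_\pm(x))^2}.
\end{equation*}
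Thus the integral over $Y$ of the density~\eqref{weight} for $\chi P^0$ is at most $CF^*(X)^2$.
For fixed $X\neq 0$ we have $\sqrt Ny_\pm(\epsilon X)\to0$, so this integral tends to $|f(X)|^2$
if $X\in I$, and to $0$ otherwise. By dominated convergence, $\|\chi P^0\|\to\|f\|_I$.

Next we make the function holomorphic. By Lemma~\ref{normal} we have $u\le\tilde u$, and
\begin{equation*}
NQ-U_N=Nu-2\gamma m\im t-2\beta my+O(\ell|t|^2).
\end{equation*}
For large $N$ we have $2(\gamma m-\sigma\ell)\ge(s-\sigma)\ell\ge4A\ell\im t$. So if $A$ is
large, then~\eqref{test} gives
\begin{equation*}
\lambda|P^0|^2e^{-U_N}\le F^2e^{-\ell|t|^2},\qquad|\xi|\le r .
\end{equation*}
Consequently $\int|P^0\bar\partial\chi|^2e^{-U_N}d^2z\le C\sqrt Ne^{-c\ell}$. Apply parts (ii)
and (iii) of Lemma~\ref{global} with $\eta$ small compared to $c$. We obtain a solution of
$\bar\partial v=P^0\bar\partial\chi$ with $v=O(z^{n-1})$ and $\|v\|\to0$.

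Then $P_N=\chi P^0-v$ belongs to $\cP_n$, and $\|P_N\|\to\|f\|_I$. By Proposition~\ref{compact}
the functions $f_{P_N}$ form a normal family. By Fatou's lemma every limit $\tilde f$ satisfies
$\|\tilde f-f\|_I\le\lim\|v\|=0$. Hence $f_{P_N}\to f$.
\end{proof}

\section{Universality of correlation functions}

Let $P_0,P_1,\dotsc$ be the orthonormal polynomials for the norm $\|\cdot\|$. The eigenvalues in
the model~\eqref{tau} form a determinantal process on $\Sigma$. Its correlation functions are
$\det(K_n(z_i,z_j))$, where
\begin{equation*}
K_n(z,z')=\sum_{j<n}P_j(z)\overline{P_j(z')}\,e^{-N(Q(z)+Q(z'))/2}.
\end{equation*}
The results of Sections 1 and 2 combine into the following statement.

\begin{theorem}\label{main}
Let $Q$ satisfy \textup{\textbf{Q1--Q3}}, and let $0$ be any singular point of $\partial S$. Let
$z$ and $z'$ be the points with coordinates
\begin{equation*}
\xi=\epsilon X+\frac{iY}{\sqrt{2\kappa N}},\qquad\xi'=\epsilon X'+\frac{iY'}{\sqrt{2\kappa N}},
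\qquad\epsilon=(\kappa bN)^{-1/(\nu+1)}.
\end{equation*}
There are unimodular functions $c_N$ such that in the double scaling limit~\eqref{ds}
\begin{equation*}
\frac{\epsilon}{\sqrt{2\kappa N}}\,c_N(z)\overline{c_N(z')}\,K_n(z,z')\longrightarrow
\bK_s(X,X')\,\frac{e^{-(Y^2+Y'^2)/2}}{\sqrt\pi},
\end{equation*}
locally uniformly for $(X,Y)$ and $(X',Y')$ in the interior of $I\times\RR$. Hence all rescaled
correlation functions converge. Here $\bK_s$ is the reproducing kernel of the space $\cH_s$. For a
double point with $\nu=2k$ it is the kernel of the $k$-th equation of the Painlev\'e~II hierarchy.
For a cusp in the interior of $\Sigma$ we have $\nu=2k+\frac12$, and it is the kernel of the
$2k$-th equation of the Painlev\'e~I hierarchy.
\end{theorem}

\begin{proof}
Put $k_N(\zeta,\zeta')=\sum_{j<n}f_{P_j}(\zeta)\overline{f_{P_j}(\zeta')}$. Then
\begin{equation*}
k_N(\zeta,\zeta)=\max\{|f_P(\zeta)|^2:\ P\in\cP_n,\ \|P\|\le1\},
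\end{equation*}
and $\bK_s(\zeta,\zeta)$ has the same extremal property in $\cH_s$. By Proposition~\ref{compact}
the kernels $k_N$ are locally uniformly bounded and
$\limsup k_N(\zeta,\zeta)\le\bK_s(\zeta,\zeta)$ for every $\zeta\in\CC$. By
Proposition~\ref{approx} and Lemma~\ref{dense}, $\liminf k_N(\zeta,\zeta)\ge\bK_s(\zeta,\zeta)$. A
function holomorphic in $(\zeta,\bar\zeta')$ is determined by its values on the diagonal. So by
Montel's theorem $k_N\to\bK_s$ locally uniformly on $\CC^2$. It remains to put
$c_N=e^{-iN\im h+i\beta mx}$ and to use~\eqref{weight} and Proposition~\ref{painleve}.
\end{proof}

\begin{corollary}
Let $0$ be a cusp in the interior of $\Sigma$, let $r>0$ be small, and let $a\in\RR$. In the
limit~\eqref{ds}, the probability that there is no eigenvalue with $|\xi|<r$ and $x<a\epsilon$
tends to the Fredholm determinant $\det(1-\bK_s)$ on $L^2(-\infty,a)$.
\end{corollary}

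\begin{proof}
For $x\le-\epsilon$ we have $\im\omega\ge c|\omega|$. So~\eqref{hardy}, \eqref{linear} and
Lemma~\ref{normal}(iv) give
\begin{equation*}
\lambda K_n(z,z)\le C(1+|w|)^{2M}e^{-Nu+2m\cG}\le Ce^{-c(Y^2+|X|^{\nu+1})}.
\end{equation*}
The same argument applies for $-\epsilon\le x\le a\epsilon$ and $|y|\ge\epsilon$. For bounded
$\zeta$ the last bound follows from the boundedness of $k_N$ and Lemma~\ref{normal}(iii). By
Hadamard's inequality we can pass to the limit in the Fredholm series.
\end{proof}

Thus the eigenvalue at the tip of a cusp obeys, up to reflection and scaling, one of the higher
order Tracy--Widom laws of T.~Claeys, A.~Its and I.~Krasovsky~\cite{CIK}.

\begin{remark}
For the simplest double point and the simplest interior cusp, the scales along the axis are
$N^{-1/3}$ and $N^{-2/7}$, and the critical windows for $t_0=n/N$ have widths $N^{-2/3}$ and
$N^{-6/7}$. For the generic cusp of Laplacian growth, $\nu=\frac32$, the two scales are $N^{-2/5}$
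and $N^{-4/5}$. For cusps on $\partial\Sigma$ the kernel $\bK_s$ is determined by~\eqref{rays} and
has infinite rank by Lemma~\ref{dense}, but we have not identified it with a Painlev\'e kernel.
\end{remark}

\part{The Tau-Function of a Contour with a Cusp}

\section{Mathematical set-up}

In this part $S$ lies in the interior of $\Sigma$ and is bounded by a Jordan curve $\Gamma$ whose
only singular point is a cusp at $0$. Thus
\begin{equation*}
\nu=2k+\tfrac12,\qquad\ell=(\kappa bN)^{1/(4k+3)},\qquad\epsilon=\ell^{-2}.
\end{equation*}
Let $G$ be the conformal map of the exterior of $\Gamma$ onto the exterior of the unit disk, with
$G(z)\sim z/\rho$ at $\infty$ and $\rho>0$. Then $\cG=\log|G|$ off $S$, and $\gamma$ is the limit
of $|z|^{-1/2}\log|G(z)|$ as $z\to0$ along the negative axis. We take $n=N+m$ with $|m|\le C\ell$,
and now put $s=\gamma m/\ell$. All estimates are uniform in $m$.

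\subsection{Exterior functions}
Define the parameter $\omega$ by $G(z)=G(0)e^{-i\omega}$, and write $z=T(\omega)$. By reflection,
$T$ is holomorphic across the real axis, and near the cusp $\omega=\gamma t+O(t^2)$ is holomorphic
in $t$. Off $S$ write $\check Q=2\re g$ with $g=\log z+c_Q/2+O(1/z)$. We adjust $h$ by an imaginary
constant so that $g=h-i\vartheta$ near $0$. Let $D$ be the holomorphic function without zeros in
the exterior of $\Gamma$, including $\infty$, such that
\begin{equation*}
|D|^4=\partial\bar\partial Q\ \text{ on }\Gamma,\qquad D(\infty)>0 .
\end{equation*}
Put
\begin{equation*}
B=D\sqrt{G'},\qquad E=e^{Ng}G^mB,\qquad E^\vee=\frac1{E\,T'(\omega)} .
\end{equation*}
Then $|B|^2|T'|=\sqrt{\partial\bar\partial Q}$ on $\Gamma$, and at $\infty$
\begin{equation}\label{Lambda}
E\sim\Lambda z^n,\qquad E^\vee\sim i\Lambda^{-1}z^{-n-1},\qquad
\Lambda=e^{Nc_Q/2}\rho^{-m-1/2}D(\infty).
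\end{equation}

These functions continue analytically across $\Gamma\setminus\{0\}$. In the sector
$|\arg\xi|\le\delta_0$ near the cusp they have two \emph{branches}, continued from $\Gamma_+$ and
from $\Gamma_-$. For each branch put $\hat u=Q-2\re g$. This is $u_\pm$ in the sector, and
elsewhere it is $u$ or its continuation across $\Gamma$. Near $\Gamma$ and away from the cusp,
$\hat u$ is comparable to $\dist(z,\Gamma)^2$. The function $\log|G|$ is H\"older continuous of
order $\frac12$ and vanishes on the arc of $\Gamma$ from which the branch is continued. So the
argument for~\eqref{linear}, together with \textbf{Q1} and \textbf{Q2}, gives on $\Sigma$
\begin{equation}\label{Ebound}
\big|2m\log|G|\big|\le C+N\hat u/4,\qquad|E|^2e^{-NQ}\le C|z|^{-1/2}e^{-N\hat u/2}.
\end{equation}

\begin{lemma}\label{sharp}
There is a subharmonic function $\tilde U_N$ satisfying~\eqref{minor} with $e_N=O(\log N)$.
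\end{lemma}

\begin{proof}
By~\eqref{Ebound} we have $U_N\le NQ+C$ on $\Sigma$. For $m\ge0$ take $\tilde U_N=U_N$.

Let $m<0$, and let $\mu_0$ be the harmonic measure on $\Gamma$ at $\infty$. Its density with
respect to arc length is $O(|z|^{-1/2})$, so a disk of radius $r$ has measure $O(r^{1/2})$. Fix a
large $A$. If $z'\in\Gamma$ and $|z'|\ge A\epsilon$, then $S$ contains a disk of radius
$r_1=c(A\epsilon)^\nu$ at distance $O(r_1)$ from $z'$. Spread the mass at $z'$ uniformly over this
disk. Spread the remaining mass, which is $O(1/\ell)$, over a fixed disk in $S$. The resulting
measure $\tilde\mu_0$ has density at most $C(A\epsilon)^{-\nu-1/2}$. Since
$|m|\epsilon^{-\nu-1/2}\le CN$, we have $N\mu+m\tilde\mu_0\ge0$ if $A$ is large. Hence
\begin{equation*}
\tilde U_N=U_N+m\int\log|z-z'|^2\,d(\tilde\mu_0-\mu_0)(z')
\end{equation*}
is subharmonic. Uniformly in $z$, the first spreading changes the potential by
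$O(r_1^{1/2}\log N)$ and the second by $O(\ell^{-1}\log N)$. Both are $O(\ell^{-1}\log N)$.
\end{proof}

\subsection{Matching at the cusp}
Write $\omega=\omega_0(\xi)+t\,\omega_1(\xi)$, where $\omega_0,\omega_1$ are holomorphic,
$\omega_0(0)=0$ and $\omega_1(0)=\gamma$. Put
\begin{equation*}
s(\xi)=m\omega_1(\xi)/\ell,\qquad h_N=Nh-im\omega_0+m\log G(0),\qquad\theta=\theta_{s(\xi)}(w).
\end{equation*}
Fix a small $r>0$. For $|\xi|\le r$ the value $s(\xi)$ stays in a compact complex neighborhood of
a real interval, on which~\eqref{asym} holds uniformly. From now on $\phi_j$, $\psi^\pm_j$ and $A_j$
are taken at the parameter $s(\xi)$. We have
\begin{equation*}
E=e^{h_N-i\theta}\,t^{-1/2}\alpha(t),\qquad E^\vee=e^{-h_N+i\theta}\,t^{-1/2}\alpha^\vee(t),
\end{equation*}
where $\alpha=t^{1/2}B$ and $\alpha^\vee=t/(\alpha T')$ are holomorphic in $t$, have no zeros, and
do not depend on $N$. The quotient $T'/t$ is positive at $0$, so the formula for $|B|^2|T'|$ gives
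\begin{equation}\label{alpha}
\sqrt\kappa\,\alpha^\vee(0)=\overline{\alpha(0)} .
\end{equation}

The function $\Upsilon=(1-e^{-i\omega})^{-1}$ is holomorphic off $S$ and vanishes at $\infty$. It
satisfies $\Upsilon+\overline\Upsilon=1$ on $\Gamma$, and $\Upsilon=1/(i\gamma t)+O(1)$ at the cusp.
Fix an integer $M\geq2$, to be chosen large, and let $A_j^M$ be the series $A_j$ truncated after the
term $w^{-M}$. Put
\begin{equation*}
\varkappa=\gamma H(s)/\ell .
\end{equation*}

\begin{lemma}\label{match}
There are holomorphic functions $a_j,a_j^\vee$ on the disk $|\xi|<r$, bounded uniformly in $N$, and
polynomials $R=1+\sum_{l=1}^Mc_l\Upsilon^l$ and $R^\vee=1+\sum_{l=1}^Mc^\vee_l\Upsilon^l$ in
$\Upsilon$, such that
\begin{equation*}
\sum_{j=0,1}a_j\ell^{-j}A_j^M(\ell t)=\alpha R,\qquad
\sum_{j=0,1}a^\vee_j\ell^{-j}A_j^M(-\ell t)=\alpha^\vee R^\vee .
\end{equation*}
Moreover $a_0(0)\to\alpha(0)$, $a_0^\vee(0)\to\alpha^\vee(0)$, the coefficients $c_l,c_l^\vee$ are
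$O(\ell^{-l})$, and
\begin{equation}\label{RR}
\overline R=(1+\varkappa)R^\vee+O(\epsilon/|z|)\qquad\text{for }z\in\Gamma,\ |z|\ge\epsilon .
\end{equation}
\end{lemma}

\begin{proof}
Consider the linear map
\begin{equation*}
(a_0,a_1,c_1,\dotsc,c_M)\mapsto\sum_ja_j\ell^{-j}A_j^M(\ell t)-\alpha\sum_lc_l\Upsilon^l
\end{equation*}
from $H^\infty(|\xi|<r)^2\times\CC^M$ to $t^{-M}H^\infty(|t|<\sqrt r)$. It differs by $O(1/\ell)$ in
norm from the map with values $a_0+ta_1-\alpha\sum c_l\Upsilon^l$. The latter is an isomorphism: the
$c_l$ are determined by the polar part, and $a_0,a_1$ by the even and odd parts of the remainder. So
$\alpha$ has a preimage, and $a_0+ta_1=\alpha+O(1/\ell)$.

In the first sum the coefficient of $t^{-l}$ is $O(\ell^{-l})$, and the coefficient of $t^{-1}$ is
$-i\alpha(0)H(s)/\ell+O(\ell^{-2})$. Hence $c_l=O(\ell^{-l})$ and $c_1=\varkappa+O(\ell^{-2})$. The
second equation is solved in the same way, and $c_1^\vee=-\varkappa+O(\ell^{-2})$. Since $\varkappa$
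is real, on $\Gamma$ we have $1+\varkappa\overline\Upsilon=1+\varkappa-\varkappa\Upsilon$. Together
with $\Upsilon=O(|z|^{-1/2})$ this gives~\eqref{RR}.
\end{proof}

\section{Orthogonal polynomial and its dual}

Let $\chi$ be a cut-off function as in the proof of Proposition~\ref{approx}. On the complement of
the disk $|\xi|<r/4$, let $\chi_0$ be a fixed smooth function that equals $1$ off $S$ and in a thin
collar of $\Gamma$, and vanishes in $S$ outside a slightly wider collar. Define
\begin{equation*}
P^{\mathrm{in}}=e^{h_N}\sum_{j=0,1}a_j\ell^{1/2-j}\phi_j(\zeta),\qquad
P^0=\chi P^{\mathrm{in}}+(1-\chi)\chi_0ER .
\end{equation*}
By~\eqref{asym} and Lemma~\ref{match}, for $|w|\ge1$ we have
\begin{equation}\label{Pin}
P^{\mathrm{in}}=\sum_{\text{branches}}E\,\big(R+O(|w|^{-M})\big).
\end{equation}
In the sector $|\arg\xi|\le\delta_0$ the two terms come from $-\psi^-$ and $\psi^+$. Outside the
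sector there is one term.

\begin{lemma}\label{primal}
If $M$ is large, there is a polynomial $P=\Lambda z^n+\dotsb$ such that $\|P-P^0\|=O(N^{-2})$.
\end{lemma}

\begin{proof}
On $S$, away from the cusp, \eqref{Ebound} gives $|E|^2\le Ce^{U_N-N\hat u/2}$. So $|E|^2e^{-U_N}$
is bounded there, and it is $O(e^{-cN})$ where $\chi_0\ne1$. On the support of $\bar\partial\chi$,
the branch that belongs to the farther of the arcs $\Gamma_\pm$ has $\hat u-u\ge c$. It also
contributes $O(e^{-cN})$. Hence~\eqref{Pin} gives $|\bar\partial P^0|^2\le C\ell^{-2M}e^{U_N}$, and
$\bar\partial P^0$ is supported in a fixed disk. By Lemmas~\ref{global}(ii) and~\ref{sharp}, the
equation $\bar\partial v=\bar\partial P^0$ has a solution with $v=O(z^{n-1})$ and
$\|v\|^2=O(N^{C_0}\ell^{-2M})$, where $C_0$ does not depend on $M$. Take $P=P^0-v$ and
use~\eqref{Lambda}.
\end{proof}

Next we construct an approximate Cauchy transform of $\overline Pe^{-NQ}$. For $|\xi|\le r$ put
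$V_\pm=\pm k_\pm(x)(y-y_\pm(x))$. The factors $k_\pm>0$ are chosen so that on the curve
$y=y_\pm(x)$ the gradient of $V_\pm$ in the $z$-plane has length $\sqrt{2\partial\bar\partial Q}$.
Since $\nu\ge\frac52$, these functions are $C^2$, and $V_-=-V_+$ for $x\le0$. Extend them along the
rest of $\Gamma$ to a $C^2$ function $V$ that vanishes on $\Gamma$ and has outer normal derivative
$\sqrt{2\partial\bar\partial Q}$. Thus each branch has its own $V$.

Let $\mathcal E$ be the truncated error function: it is continuous, equals $0$ for $y\le-\log N$,
equals $1$ for $y\ge\log N$, and in between $\mathcal E'(y)$ is a constant multiple of $e^{-y^2}$. The
constant differs from $\pi^{-1/2}$ by less than any power of $N$, and
$\mathcal E(y)+\mathcal E(-y)=1$. Define
\begin{align*}
\Xi^{\mathrm{in}}&=ie^{-h_N}\sum_{j=0,1}a_j^\vee\ell^{1/2-j}
\Big(\psi_j^+\,\mathcal E(\sqrt NV_+)+\psi_j^-\,\mathcal E(\sqrt NV_-)\Big),\\
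\Xi^{\mathrm{out}}&=E^\vee R^\vee\,\mathcal E(\sqrt NV).
\end{align*}
Away from $\Gamma$ the last factor is understood as $1$ off $S$ and as $0$ on $S$. Finally, put
\begin{equation*}
Z=\sqrt{\frac{2\pi^3}{N}}\,(1+\varkappa),\qquad
\overline{P^\vee}=\frac{Z}{\pi i}\,e^{NQ}\big(\chi\,\bar\partial\Xi^{\mathrm{in}}
+(1-\chi)\,\bar\partial\Xi^{\mathrm{out}}\big).
\end{equation*}
The support of $P^\vee$ lies in $\Sigma$. Let $\langle\,,\rangle$ be the inner product of the norm
$\|\cdot\|$.

\begin{lemma}\label{dual}
If $M$ is large, then every polynomial $F=\Lambda z^n+\dotsb$ satisfies
\begin{equation*}
\langle F,P^\vee\rangle=Z+O(N^{-2})\|F\| .
\end{equation*}
\end{lemma}

\begin{proof}
Let $\Xi=\chi\Xi^{\mathrm{in}}+(1-\chi)\Xi^{\mathrm{out}}$. By Stokes' theorem and~\eqref{Lambda},
$\int_\CC F\,\bar\partial\Xi\,d^2z=\pi i$. So it suffices to estimate the integral of
$F\,(\Xi^{\mathrm{in}}-\Xi^{\mathrm{out}})\,\bar\partial\chi$.

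On the support of $\bar\partial\chi$ we have $|E^\vee|\,\mathcal E(\sqrt NV)\le Ce^{-U_N/2}$. Off $S$
this is immediate. On $S$, where the left side is non-zero, we have
$|E^\vee|\le Ce^{-U_N/2+NV^2/2}$ and $\mathcal E(\sqrt NV)\le Ce^{-NV^2}$. Near the negative axis,
$\psi^+$ and $\psi^-$ differ by $\phi$, which is smaller than they are by a factor $O(e^{-cN})$. So
\eqref{asym} and Lemma~\ref{match} give
$|\Xi^{\mathrm{in}}-\Xi^{\mathrm{out}}|\le C\ell^{-M}e^{-U_N/2}$. By Lemma~\ref{global}(i) the
integral is $O(\sqrt N\ell^{-M})\|F\|$.
\end{proof}

The main point is that the two constructions give almost the same function.

\begin{proposition}\label{compare}
We have
\begin{equation*}
\int_\Sigma|P^\vee-P^0|\,\big(|P^\vee|+|P^0|\big)\,e^{-NQ}d^2z=o\big(N^{-1/2}\ell^{-1}\big).
\end{equation*}
\end{proposition}

\begin{proof}
Fix a large $L$. We split $\Sigma$ into the region $|\xi|<r$, $X\le L$, and its complement.

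\emph{The first region.} We claim that there
\begin{equation}\label{dom}
\big(|P^0|^2+|P^\vee|^2\big)e^{-NQ}\le C_L\,\ell\,e^{-c(Y^2+|X|^{\nu+1})} .
\end{equation}
For bounded $\zeta$ this follows from the definitions, since
$|e^{h_N}|^2e^{-NQ}=e^{-NW+O(\ell|\xi|)}$ and both $NW$ and $NV_\pm^2$ equal $(1+o(1))Y^2+o(1)$. For
$P^0$ and $|w|\ge1$ it follows from~\eqref{Pin}, \eqref{Ebound} and Lemma~\ref{normal}. The remaining
part of the support of $P^\vee$ lies near the negative axis. There $V_-=-V_+$, so
$\bar\partial\Xi^{\mathrm{in}}$ involves only $\psi^+-\psi^-=\phi$. By~\eqref{asym},
\begin{equation*}
|P^\vee|e^{-NQ/2}\le C\ell^{1/2}\exp\big\{N(W/2+\im\vartheta-V_+^2)+O(|w|)\big\}.
\end{equation*}
Since $V_+^2=(2\kappa+o(1))y^2$, the claim follows from~\eqref{front}.

For fixed $(X,Y)$ we have $\sqrt NV_\pm\to\pm Y$ and
$\bar\partial V_\pm\to\pm\frac i2\sqrt{2\kappa}$. Therefore
\begin{align*}
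\ell^{-1/2}e^{-i\im h_N}P^0e^{-NQ/2}&=\alpha(0)\,\phi_0(X)\,e^{-Y^2/2}+o(1),\\
\ell^{-1/2}e^{i\im h_N}\overline{P^\vee}e^{-NQ/2}&=i\sqrt\kappa\,\alpha^\vee(0)\,\phi_0(X)\,
e^{-Y^2/2}+o(1).
\end{align*}
By~\eqref{alpha} and $\bar\phi_0=i\phi_0$, the two main terms are complex conjugate. The area element
is comparable to $\epsilon N^{-1/2}dX\,dY$, and $\ell\epsilon=\ell^{-1}$. By~\eqref{dom} and dominated
convergence, the first region contributes $o(N^{-1/2}\ell^{-1})$.

\emph{The complement.} Here $P^0$ and $P^\vee$ are sums over at most two branches, and we compare them
term by term. Put $\delta_1=N^{-1/2}\log N$. Outside the band $|V|\le\delta_1$ the term of $P^\vee$
vanishes. There $N\hat u\ge c\log^2N$, so by~\eqref{Ebound} the norm of the term of $P^0$ is smaller
than any power of $N$.

On $\Gamma$ the outer normal is $iT'/|T'|$, and $V^2$ and $\hat u$ agree to second order. The third
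derivatives of $\hat u$ are bounded. Also $|T'|$ is comparable to $|z|^{1/2}$, and $\delta_1=o(\epsilon)$.
So in the band we have
\begin{gather*}
NV^2=N\hat u+O(N\delta_1^3),\qquad|G|^{2m}=1+O(\ell\delta_1|z|^{-1/2}),\\
\bar\partial V=\frac{i}{\sqrt2}\,|B|^2\,T'\,\big(1+O(\delta_1/|z|)\big).
\end{gather*}
For $|z|\ge\epsilon$ all three errors are $O(\ell\delta_1|z|^{-1/2})$, and so are the variations of $R$
and $R^\vee$ across the band. From the identity
\begin{equation*}
E^\vee e^{-N\hat u}=\frac{\overline E\,e^{-NQ}}{|G|^{2m}|B|^2\,T'}
\end{equation*}
and from~\eqref{asym} we find that the term of $\overline{P^\vee}$ equals
\begin{equation*}
\overline E\,\big((1+\varkappa)R^\vee+O(\epsilon/|z|+\ell\delta_1|z|^{-1/2})\big).
\end{equation*}
By~\eqref{RR} and~\eqref{Pin}, the terms of $P^\vee$ and $P^0$ differ by
$|E|\,O(\epsilon/|z|+\ell\delta_1|z|^{-1/2})$. Now use~\eqref{Ebound} and integrate across the bands.
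The contribution of the complement is at most
\begin{equation*}
\frac{C}{\sqrt N}\int_{cL\epsilon}^{C}\Big(\frac{\epsilon}{x}+\frac{\ell\delta_1}{\sqrt x}\Big)
\frac{dx}{\sqrt x}\le\frac{C}{\sqrt N\,\ell}\Big(L^{-1/2}+\ell^2\delta_1\log N\Big),
\end{equation*}
with $C$ independent of $L$. Since $\ell^2=O(N^{2/7})$, the second term in the bracket tends to zero.
Let $N\to\infty$ and then $L\to\infty$.
\end{proof}

\section{Double scaling limit of the tau-function}

Define the $\tau$-function of the Painlev\'e transcendent $q$ from Section 1.4 by
\begin{equation*}
\log\tau_{\mathrm{PI}}(s)=\int_0^sH(s_1)\,ds_1 .
\end{equation*}
By~\eqref{Hq} it satisfies $d^2\log\tau_{\mathrm{PI}}/ds^2=-q(-s)$.

\begin{theorem}\label{tauthm}
Let $Q$ satisfy \textup{\textbf{Q1--Q2}}. Suppose that the droplet lies in the interior of $\Sigma$ and
is bounded by a Jordan curve with exactly one singular point, a cusp of order $\nu=2k+\frac12$. Put
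$\ell=(\kappa bN)^{1/(4k+3)}$ and $s=\gamma m/\ell$. Then, as $N\to\infty$, uniformly for bounded $s$,
\begin{equation}\label{norms}
\frac{\tau_{N+m+1}}{\tau_{N+m}}=\sqrt{\frac{2\pi^3}{N}}\;\frac{e^{-Nc_Q}\rho^{2m+1}}{D(\infty)^2}
\Big(1+\frac{\gamma H(s)}{\ell}+o\big(\ell^{-1}\big)\Big),
\end{equation}
and
\begin{equation}\label{free}
\log\frac{\tau_{N+m}}{\tau_N}=mL_N+m^2\log\rho+\log\tau_{\mathrm{PI}}(s)+o(1),
\end{equation}
where $L_N=-Nc_Q+\frac12\log(2\pi^3/N)-2\log D(\infty)$.
\end{theorem}

\begin{proof}
The integral $\tau_n$ is the Gram determinant of $1,z,\dotsc,z^{n-1}$. Hence
$\Lambda^2\tau_{n+1}/\tau_n$ is the minimum of $\|F\|^2$ over the polynomials $F=\Lambda z^n+\dotsb$.

The bounds in the proof of Proposition~\ref{compare} show that $\|P^0\|$ and $\|P^\vee\|$ are bounded.
Let $P$ be the polynomial from Lemma~\ref{primal}. By Lemma~\ref{dual},
$\langle P,P^\vee\rangle=Z+O(N^{-2})$. By Proposition~\ref{compare}, both $\|P\|^2$ and $\|P^\vee\|^2$
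differ from this number by $o(N^{-1/2}\ell^{-1})$, so both equal $Z(1+o(\ell^{-1}))$. Thus the minimum is
at most $Z(1+o(\ell^{-1}))$. On the other hand, for every $F$ Lemma~\ref{dual} gives
\begin{equation*}
Z\le\|F\|\,\big(\|P^\vee\|+O(N^{-2})\big),
\end{equation*}
so the minimum is at least $Z(1+o(\ell^{-1}))$. In view of~\eqref{Lambda}, this proves~\eqref{norms}.

To obtain~\eqref{free}, take logarithms in~\eqref{norms} and add the $|m|=O(\ell)$ consecutive terms. The
exponents of $\rho$ add up to $m^2$, and the terms $\gamma H/\ell$ form a Riemann sum for
$\log\tau_{\mathrm{PI}}(s)$.
\end{proof}

\begin{remark}
For the potential $Q=|z|^2-2\re\sum t_jz^j$ of Remark~\ref{examples}, the constant $-c_Q$ is the harmonic
moment $v_0$ of the interior. With $t_0=1+m/N$, the terms $Nmv_0+m^2\log\rho$ in~\eqref{free} form the
Taylor polynomial of $N^2\log\tau$ given by the identities $\partial\log\tau/\partial t_0=v_0$
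and~\eqref{ward} of~\cite{Ta}. Thus the free boson accounts for the Gaussian part of the $\tau$-function
even at a cusp. In the critical window the cusp contributes the factor $\tau_{\mathrm{PI}}(s)$, which
depends on the contour and on the potential only through $k$ and the scale of $s$.
\end{remark}

\begin{remark}
In both parts we have varied only the time $t_0$. Critical deformations of the other harmonic moments
should switch on the higher times of the Painlev\'e hierarchies. For a double point one expects an analog
of~\eqref{free} with the Tracy--Widom distribution, which appears in the example studied in~\cite{BSY}.
These extensions are not proved here.
\end{remark}

\end{document}
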